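# The Kolmogorov–Johnson–Mehl–Avrami law for the 2-dimensional Allen–Cahn equation with small noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalised Allen–Cahn equation on $\mathbb R^2$ with an external field and a space-time white noise of strength $\sqrt{2\varepsilon}$, started in its metastable state. We prove that it decays by nucleation and growth. On a space-time scale $T_\varepsilon=e^{(\Gamma/3+o(1))/\varepsilon}$, where $\Gamma$ is the energy of the critical droplet, the solution converges to the Kolmogorov–Johnson–Mehl–Avrami model: discs of the stable phase appear at the points of a Poisson process and grow at the speed of the deterministic front.

The proof rests on an exponential loss of memory in space and time. It shows that the fate of a nearly critical droplet is determined by the noise close to it.

As an application we obtain Avrami's law $1-e^{-\pi c_*^2t^3/3}$ for the transformed fraction, uniformly in time.

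## 1 Introduction

The subject of this article is the decay of a metastable phase that fills the whole plane. The deterministic model is

$$(\partial_t-\Delta)X=-X^3+X+h,\qquad 0<h<\tfrac{2}{3\sqrt3}.\tag{1.1}$$

The right hand side has three zeros $m_-<m_0<m_+$. Both $m_-$ and $m_+$ are stable, but $m_+$ has the lower potential, and a flat interface advances into the phase $m_-$ with speed $c_*=3|m_0|/\sqrt2$. We start from $m_-$ and add a small space-time white noise $\xi$. In two dimensions this requires a renormalisation [DPD03, MW17], and the equation formally reads

$$(\partial_t-\Delta)X=-X^3+(1+3\varepsilon\infty)X+h+\sqrt{2\varepsilon}\,\xi\quad\text{on }(0,\infty)\times\mathbb R^2,\qquad X(0)=m_-.\tag{1.2}$$

On a fixed bounded domain, metastability for equations of this type is well understood. Large deviations were obtained in [FJL82, HW15], and Eyring–Kramers laws in [BG13, BGW17, TW20], among others; see also the recent work [BD26]. In that setting a single rare fluctuation causes the whole transition.

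In the plane, rare fluctuations occur somewhere at all times. The accepted description goes back to Kolmogorov [Ko37], Johnson and Mehl [JM39] and Avrami [Av39]. It postulates that droplets of the stable phase are born independently, at a rate $J$ per unit time and area, and then grow at a constant speed $c$. The transformed fraction at time $t$ is then $1-\exp(-\pi Jc^2t^3/3)$. Langer's theory [La69] predicts $J\approx e^{-\Gamma/\varepsilon}$, so the lifetime of the metastable phase should be about $e^{\Gamma/(3\varepsilon)}$.

The problem is to derive this picture from a dynamics in which neither nucleation nor growth is put in by hand. The closest rigorous results concern the kinetic Ising model in infinite volume. Dehghanpour and Schonmann [DS97] and Cerf and Manzo [CM13] treated the low temperature limit, and Schonmann and Shlosman [SS98] the limit of small field. These works identify the exponential order of the relaxation time. Sharper results, such as [BHS10, GMV20], concern the first droplet in a finite box. We are not aware of a derivation of the Poisson structure or of Avrami's law for any of these dynamics. For stochastic PDEs in infinite volume we do not know of a result even on the exponential order.

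We prove the full picture for (1.2). Theorem 3.1 gives the scaling limit and the exponent $\Gamma/3$, and Theorem 7.1 gives Avrami's law.

The main obstacle is that large deviations determine probabilities only up to factors $e^{o(1/\varepsilon)}$. They cannot tell which of the nearly critical fluctuations succeed. Moreover, the outcome depends sensitively on the state in which a fluctuation finds the system. To obtain Poisson statistics one must show that the outcome is nevertheless a function of the nearby noise alone.

For this we use the idea behind the exponential loss of memory theorem of Tsatsoulis and Weber [TW20], which extends work of Martinelli, Olivieri and Scoppola [MOS89] to a small 2-dimensional torus. Two solutions driven by the same noise contract during "good" times and separate at a controlled rate during "bad" times, and the good times prevail. We prove a version of this that is local in space. It couples the solution in the plane to independent solutions on mesoscopic tori, so accurately that the coupling survives the unstable passage near the critical droplet. The same splitting of time shows that the noise does not change the speed of fronts in the limit. From [TW20] we also take the method of ending an undecided period by repeated attempts of very small cost.

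### 1.1 Outline

Section 2 sets up the equation. Section 3 states the main theorem and the four propositions on which it rests, and Section 4 deduces the theorem from them. The propositions are proved in Sections 5 and 6. Section 7 contains Avrami's law. The appendices contain the a priori bounds and three lemmas on the deterministic equation.

### 1.2 Notation

Space-time points are written $z=(t,x)\in\mathbb R^3$, and $\lfloor z\rfloor\in\mathbb Z^3$ is the integer part. Space-time distances are taken in the maximum norm. We set $Q_R(z)=z+[-R,R]^3$ and $Q_R^-(z)=z+[-R,0]\times[-R,R]^2$, and omit $z$ if $z=0$. The closed Euclidean disc in $\mathbb R^2$ is $B(x,r)$.

We write $\mathcal C^\beta$ for the parabolic Hölder–Besov spaces, as in [Ha14]. The symbol $\|\cdot\|_Q$ denotes the norm of the space of restrictions of $\mathcal C^{-1/8}$ to the interior of a box $Q$. Constants $c,C>0$ never depend on $\varepsilon$.

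## 2 Preliminaries

Put $a=m_0-m_-$ and $b=m_+-m_-$. In the variable $u=X-m_-$, equation (1.1) becomes

$$(\partial_t-\Delta)u=f(u),\qquad f(u)=-u(u-a)(u-b).\tag{2.1}$$

Here $0<2a<b$, $c_*=(b-2a)/\sqrt2$ and $f'\le1$. The potential $F(u)=\frac{ab}2u^2-\frac{a+b}3u^3+\frac14u^4$ satisfies $F'=-f$ and $F(b)<F(0)<F(a)$. Let $E(u)=\int\frac12|\nabla u|^2+F(u)$ and

$$\Gamma:=\inf\Big\{\tfrac12\|\nabla u\|_{L^2}^2:\ u\in H^1(\mathbb R^2)\setminus\{0\},\ \int F(u)\le0\Big\}.\tag{2.2}$$

We have $\Gamma<\infty$ since $F(b)<0$, and $\Gamma>0$ since $\|u\|_{L^3}^3\le C\|\nabla u\|_{L^2}\|u\|_{L^2}^2$. The number $\Gamma$ is the least energy of a non-zero stationary solution in $H^1$, the critical droplet [BGK83]. We only use (2.2).

**The remainder equation.** Extend $\xi$ by zero to negative times and let $(\mathcal F_t)$ be its filtration. Let $K$ be the heat kernel multiplied by a smooth cut-off which equals $1$ near the origin and is supported in $Q_1$. Then $(\partial_t-\Delta)K=\delta_0+K'$ with $K'$ smooth.

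Let $Z=\sqrt2K*\xi$. Let $Z^{:2:},Z^{:3:}$ be its Wick powers, formed with the time-independent constant given by the variance at times $t\ge1$, and equal to zero for $t<0$. Adding a fixed finite number to this constant changes none of the statements below. As in [DPD03], equation (1.2) means that $X=m_-+\sqrt\varepsilon Z+v$, where $v=0$ for $t\le0$ and

$$(\partial_t-\Delta)v=f(v)+A(v)\quad\text{on }\mathbb R^3.\tag{2.3}$$

Here $A(v)=A_0+A_1v+A_2v^2$ is the polynomial

$$A(v)=\sqrt\varepsilon f'(v)Z+\tfrac\varepsilon2f''(v)Z^{:2:}-\varepsilon^{3/2}Z^{:3:}-\sqrt{2\varepsilon}\,K'*\xi .$$

We identify $A$ with its coefficients. They lie in $\mathcal C^{-1/8}_{\rm loc}$, and all moments of $\|A\|_{Q_2(z)}$ are bounded uniformly in $z$ and $\varepsilon\le1$. The field $A$ is adapted, and its restriction to $Q_R(z)$ depends only on the noise in $Q_{R+1}(z)$.

Existence and uniqueness, on tori and in the plane, are proved in [MW17]; the constant $h$ can be absorbed into the third Wick power. More generally, a *solution for $A$* is any $v\in\mathcal C^{1/2}_{\rm loc}(\mathbb R^3)$ satisfying (2.3), where $A$ is an arbitrary triple in $\mathcal C^{-1/8}_{\rm loc}$.

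**Lemma 2.1.** (i) *Let $w\in\mathcal C^{1/2}(Q_2^-)$ solve $(\partial_t-\Delta)w=\sum_{j=0}^3D_jw^j$ with $|w|\le M$ and $\|D_j\|_{Q_2^-}\le M$. Then $\|w\|_{\mathcal C^{3/4}(Q_1^-)}\le C(M)$.*

(ii) *Every solution for $A$ satisfies $\sup_{Q_1^-(z)}|v|\le C(1+\|A\|_{Q_2^-(z)})^2$.*

*Proof.* See Appendix A. ∎

**Controls.** For $g\in L^2(\mathbb R^3)$ let $I(g)=\frac14\|g\|_{L^2}^2$ and $\zeta_g=K*g$. By maximal regularity, $\zeta_g$ is bounded by $C\|g\|_{L^2}$ in $L^\infty_tH^1\cap L^2_tH^2$, and $\partial_t\zeta_g$ is bounded likewise in $L^2$. Define

$$A[g](v)=f(v+\zeta_g)-f(v)-K'*g.$$

A solution for $A[g]$ is called a *$g$-solution*. Equivalently, $u=v+\zeta_g$ solves $(\partial_t-\Delta)u=f(u)+g$.

Since $H^1(\mathbb R^2)\subset L^p$ for $2\le p<\infty$, the quantity $\sup_z\|A[g]\|_{Q_2(z)}$ is bounded in terms of $I(g)$ and tends to $0$ with $I(g)$. By Lemma 2.1, $g$-solutions are therefore bounded in terms of $I(g)$. Comparison with the ODE $\dot u=f(u)$ shows that bounded solutions of (2.1) defined for all negative times take values in $[0,b]$.

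**Lemma 2.2.** *Let $v_n$ be solutions for $A^n$. Suppose that $\|A^n-A[g_n]\|_{Q_{R_n}}\to0$, where $R_n\to\infty$ and $I(g_n)\le M$. Then, along a subsequence, $g_n\to g$ weakly with $I(g)\le M$, $A^n\to A[g]$ in $\mathcal C^{-1/8}_{\rm loc}$, and $v_n$ converges in $\mathcal C^{1/2}_{\rm loc}$ to a $g$-solution.*

*Proof.* If $g_n\to g$ weakly, then $\zeta_{g_n}\to\zeta_g$ in $L^2_{\rm loc}$, and by interpolation in $L^p_{\rm loc}$ for all $p<\infty$. Hence $A[g_n]\to A[g]$ locally. Lemma 2.1 gives compactness of $v_n$. We can pass to the limit in (2.3) because the product $\mathcal C^{1/2}\times\mathcal C^{-1/8}\to\mathcal C^{-1/8}$ is continuous. ∎

The field $A$ is a linear function of rescaled Banach space valued Wiener chaoses. The large deviation principle for such variables [HW15, Section 3] gives the following bounds. They are uniform in $z$ because only finitely many laws occur.

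**Proposition 2.3.** *Fix $R,M,\kappa>0$ and $g_0\in L^2(\mathbb R^3)$. As $\varepsilon\to0$, uniformly in $z=(k,x)\in\mathbb Z^3$,*

$$\mathbb P\big(\|A-A[g]\|_{Q_R(z)}>\kappa\text{ for all }g\text{ with }I(g)\le M\big)\le e^{-(M-o(1))/\varepsilon},\tag{2.4}$$

$$\mathbb P\big(\|A-A[g_0(\cdot-z)]\|_{Q_R(z)}\le\kappa\big)\ge e^{-(I(g_0)+o(1))/\varepsilon}\qquad\text{if }k\ge R+1.\tag{2.5}$$

Taking $M$ small in (2.4) gives $\mathbb P(\|A\|_{Q_R(z)}>\kappa)\le e^{-c/\varepsilon}$.

**Comparison.** Let $w$ be bounded and continuous with $(\partial_t-\Delta)w\le qw$, where $q\in L^1_{\rm loc}$ and $q(r,\cdot)\le\bar q(r)$. By Kato's inequality,

$$w_+(t)\le\exp\Big(\int_s^t\bar q\Big)\,e^{(t-s)\Delta}w_+(s).\tag{2.6}$$

If $v_1$ is a bounded subsolution and $v_2$ a bounded supersolution for the same $A[g]$, then (2.6) applies to $w=v_1-v_2$ with $q=\int_0^1f'(\zeta_g+v_2+\lambda w)\,d\lambda\le1$. In particular,

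$$w(s)\le0\text{ on }B(x,r)\quad\Longrightarrow\quad w(t,x)\le\|w\|_{L^\infty}\,e^{t-s-r^2/(4(t-s))}.\tag{2.7}$$

## 3 Main result and methodology

We define the nucleation rate through a finite system. Let $\ell=\lceil e^{\Gamma/(100\varepsilon)}\rceil$. Consider (1.2) on the torus of side $\ell^3$, with the same renormalisation constant. Let $p_\varepsilon$ be the probability that the spatial mean of the solution at time $\ell^4$ exceeds $m_0$, and set

$$J_\varepsilon=p_\varepsilon/\ell^{10},\qquad T_\varepsilon=J_\varepsilon^{-1/3}.$$

For a locally finite set $\Pi\subset[0,\infty)\times\mathbb R^2$ let

$$\mathcal K_t(\Pi)=\bigcup_{(s,y)\in\Pi,\ s\le t}B\big(y,c_*(t-s)\big).$$

**Theorem 3.1.** *Let $X$ solve (1.2), and let $\Pi$ be a Poisson process of unit intensity on $[0,\infty)\times\mathbb R^2$. Then*

$$\lim_{\varepsilon\to0}\varepsilon\log T_\varepsilon=\Gamma/3.$$

*Moreover, for all $t_1,\dots,t_n\ge0$ and $\varphi_1,\dots,\varphi_n\in C_c^\infty(\mathbb R^2)$, as $\varepsilon\to0$,*

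$$\big(\langle X(T_\varepsilon t_i,T_\varepsilon\,\cdot),\varphi_i\rangle\big)_{i\le n}\ \longrightarrow\ \big(\langle m_-+(m_+-m_-)\mathbf 1_{\mathcal K_{t_i}(\Pi)},\varphi_i\rangle\big)_{i\le n}\quad\text{in law.}$$

*Proof.* See Section 4. ∎

**Remark 3.2.** The powers of $\ell$ are chosen for convenience; the theorem itself determines $T_\varepsilon$ up to a factor $1+o(1)$. We do not compute the subexponential prefactor of $J_\varepsilon$, and the proof does not need it.

From now on we fix $\Gamma'\in(0.996\,\Gamma,\Gamma)$ and $0<\eta<\min(c_*/2,a/4)$, and put $c_\pm=c_*\pm\eta$. The other parameters in this section depend on $\Gamma'$ and $\eta$, but not on $\varepsilon$. We classify points first by the noise and then by the solution.

**Definition 3.3.** A point $z$ is *regular* if $\|A-A[g]\|_{Q_R(\lfloor z\rfloor)}\le1/R$ for some $g$ with $I(g)\le2\Gamma$. It is a *seed* if there is no such $g$ with $I(g)\le\Gamma'$.

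We always take $R\ge10$. By Lemma 2.1, $|v(z)|\le C_0$ at regular points, where $C_0$ does not depend on $\Gamma'$, $\eta$ or $R$. By (2.4), for small $\varepsilon$,

$$\mathbb P(z\text{ is not regular})\le\ell^{-199},\qquad\mathbb P(z\text{ is a seed})\le e^{-(\Gamma'-o(1))/\varepsilon}\le\ell^{-99.5}.\tag{3.1}$$

**Definition 3.4.** For a solution $v$, let $\mathsf d^-(t,x)$ be the median of the $2N+1$ numbers

$$\sup_{B(x,\rho)}v(t-j\tau,\cdot),\qquad j=0,\dots,2N.$$

Define $\mathsf d^+(t,x)$ in the same way with $b-v$ in place of $v$. A point is *calm* if $\mathsf d^-\le\delta$ there, and a *droplet* if $\mathsf d^+\le\delta$ there.

The median makes these notions insensitive to $N$ bad times. Both $\mathsf d^\pm$ are $1$-Lipschitz functions of $v$ in the supremum norm. Since $\delta<b/2$, a droplet is never calm.

**Proposition 3.5.** *There are $\delta,\tau,N,\rho,\rho_1,S$ such that the following holds for all large $R$, every solution $v$ and every $z=(t,x)$.*

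(i) *If $z$ is a regular droplet, then $\mathsf d^+(t+s,y)\le\delta/2$ for all $s\in[S,2S]$ and $y\in B(x,c_-s)$.*

(ii) *If $z$ is not a seed and $\mathsf d^-(z)>\delta/2$, then $(t-S,y)$ is not calm for some $y\in B(x,c_+S)$.*

(iii) *If $z$ is not a seed and all points of $Q_R^-(z)$ are calm, then the mean of $|v(t,\cdot)|$ over $B(x,\rho_1)$ is at most $\eta$. If $z$ is regular and all points of $Q_R^-(z)$ are droplets, the same holds for $|v(t,\cdot)-b|$.*

*Proof.* See Section 5.3. ∎

Iterating (i) gives the following growth property.

**(G)** If $(t,x)$ is a droplet, $s\ge S$, $y\in B(x,c_-s)$, and the segment from $(t,x)$ to $(t+s,y)$ consists of regular points, then $\mathsf d^+(t+s,y)\le\delta/2$.

A *chain* is a sequence of non-calm points $(t-iS,x_i)$, $i=0,1,\dots$, with $|x_{i+1}-x_i|\le c_+S$. Our random solutions vanish before their starting time, so iterating (ii) gives:

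**(C)** Every non-calm point starts a chain that ends in a seed.

The next proposition is the exponential loss of memory. Seeds are allowed after time $t_0$.

**Proposition 3.6.** *For all large $R$ there are $c,C>0$ with the following property. Let $r\ge2R$ and $z_0=(t_0,x_0)$, and let $v,v'$ be solutions for fields that agree on $Q_{4r}(z_0)$. Suppose that all points of $Q_{3r}(z_0)$ are regular. Suppose also that $Q_{3r}^-(z_0)$ contains no seed and is calm for both solutions. Then*

$$|v-v'|(t,x)\le C\exp\big(2(t-t_0)_+-cr\big)\qquad\text{for }(t,x)\in Q_r(z_0).$$

*Proof.* See Section 5.4. ∎

Tile $[0,\infty)\times\mathbb R^2$ by *cells* $\Lambda=o_\Lambda+[0,\ell^4]\times[0,\ell^3]^2$. For each cell, restrict $\xi$ to the spatial square of $\Lambda$ and to times after the bottom of $\Lambda$, and extend it periodically in space. Let $Z^\Lambda,A^\Lambda,v^\Lambda$ be built from this noise, with $v^\Lambda=0$ before the bottom of $\Lambda$. On boxes of fixed size $A^\Lambda$ has the law of a translate of $A$. Inside $\Lambda$, at distance more than $1$ from its boundary, $A^\Lambda=A$.

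We say that $\Lambda$ *flips* if the spatial mean of $\sqrt\varepsilon Z^\Lambda+v^\Lambda$ at the top of $\Lambda$ exceeds $a$. Cells flip independently, each with probability $p_\varepsilon$.

**Definition 3.7.** The *core* of $\Lambda$ consists of its points at distance at least $10\ell^2$ from the sides and at least $4\ell^3/c_*$ from the top and bottom. The cell is *tidy* if:

(a) All points of $\Lambda$ are regular for $A$ and for $A^\Lambda$, and the spatial mean of $\sqrt\varepsilon Z^\Lambda$ at the top lies in $[-a/4,a/4]$.

(b) All seeds of $A$ and of $A^\Lambda$ in $\Lambda$ lie in the core, within distance $3R$ of each other.

(c) If $v^\Lambda$ has a chain of at least $\ell/(2S)$ points starting at a time $t$ not later than the top, then it has a droplet at some time before $t+\ell$.

**Proposition 3.8.** *A cell fails to be tidy with probability $O(\ell^{-90.5})$.*

*Proof.* See Section 6.1. ∎

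**Proposition 3.9.** *For every $\theta>0$ there are $g_*$ with $I(g_*)\le\Gamma+\theta$ and $R_*>0$ with the following property. If $\|A-A[g_*(\cdot-z)]\|_{Q_{R_*}(z)}\le1/R_*$, then every solution for $A$ has a droplet in $Q_{R_*}(z)$.*

*Proof.* See Section 6.2. ∎

A lattice point $z$ satisfying this hypothesis is called a *trigger*.

## 4 Proof of the main theorem

Throughout this section $\varepsilon$ is small. In a tidy cell $\Lambda$ that contains a seed, choose one seed, move it back in time by $4R$, and call the result $z^\Lambda=(t^\Lambda,x^\Lambda)$. All seeds of $\Lambda$ then have times in $[t^\Lambda+R,t^\Lambda+7R]$.

**Lemma 4.1.** *Let $\Lambda$ be tidy. The following statements refer to $v^\Lambda$.*

(i) *If there is a droplet at least $3\ell^3/c_*$ before the top, then $\Lambda$ flips.*

(ii) *If $\Lambda$ contains no seed, it does not flip.*

(iii) *Suppose $\Lambda$ contains a seed. Then all points up to time $t^\Lambda$ are calm. If $\Lambda$ flips, then $\mathsf d^+\le\delta/2$ somewhere in $Q_{C\ell}(z^\Lambda)$. If it does not flip, then $\mathsf d^-\le\delta/2$ everywhere between time $t^\Lambda+\ell$ and the top.*

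*Proof.* (i) By (G) and periodicity, all points in the last $R$ units of time before the top are droplets. By Proposition 3.5(iii), the spatial mean of $v^\Lambda$ at the top is at least $b-a/4$. By (a), the cell flips.

(ii) By (C), all points up to the top are calm. By Proposition 3.5(iii), the mean of $v^\Lambda$ at the top is at most $a/4$, so the cell does not flip.

(iii) The first claim follows from (C). If $\mathsf d^-\le\delta/2$ between time $t^\Lambda+\ell$ and the top, then $\Lambda$ does not flip, as in (ii).

Otherwise, Proposition 3.5(ii) and (C) give a chain that descends from time $t^\Lambda+\ell-S$ or later to a seed. Its part before time $t^\Lambda+\ell$ has at least $\ell/(2S)$ points. By (c), there is a droplet before time $t^\Lambda+2\ell$. A droplet is not calm, so by (C) and periodicity we may take it within distance $C\ell$ of $z^\Lambda$. Now Proposition 3.5(i) gives a point with $\mathsf d^+\le\delta/2$, and $\Lambda$ flips by (i). ∎

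**Proposition 4.2.** *We have $\varepsilon\log J_\varepsilon\to-\Gamma$. Equivalently, $p_\varepsilon=\ell^{-90+o(1)}$.*

*Proof.* By Lemma 4.1(ii), (3.1) and Proposition 3.8,

$$p_\varepsilon\le\ell^{10}e^{-(\Gamma'-o(1))/\varepsilon}+C\ell^{-90.5}.$$

For the lower bound, choose $c\ell^{10}$ lattice points in the core at mutual distance more than $2R_*+2$. They are triggers independently of each other. By Lemma 4.1(i), a tidy cell with a trigger in its core flips. Hence (2.5) gives

$$p_\varepsilon\ge c\ell^{10}e^{-(\Gamma+2\theta)/\varepsilon}-C\ell^{-90.5}.$$

Since $p_\varepsilon$ depends on neither $\Gamma'$ nor $\theta$, we can let $\Gamma'\uparrow\Gamma$ and $\theta\downarrow0$. ∎

Write $T=T_\varepsilon=\ell^{100/3+o(1)}$ and $\Pi_\varepsilon=\{o_\Lambda/T:\Lambda\text{ flips}\}$. After rescaling by $T$, each cell has volume $p_\varepsilon$ and diameter $o(1)$. Hence $\Pi_\varepsilon$ converges in law to $\Pi$.

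**Proposition 4.3.** *For every $W\ge1$, in probability,*

$$\sup_{0\le t\le W}\int_{B(0,W)}\big|v(Tt,Tx)-b\mathbf 1_{\mathcal K_t(\Pi_\varepsilon)}(x)\big|\,dx\longrightarrow0 .$$

*Proof.* Let $W'=10(1+c_*)W$. All points used below lie in $Q_{TW'}$, and we only consider the $O(1/p_\varepsilon)$ cells that meet this box. By Propositions 3.8 and 4.2, with probability tending to $1$ they are all tidy. By (3.1), with probability tending to $1$ at most $\ell$ of them contain a seed. We work on these two events. The number $n_\varepsilon$ of these cells that flip has bounded expectation.

*Step 1 (Coupling).* Call a cell with a seed *fresh* if $v$ is calm on $Q^-_{3\ell^2}(z^\Lambda)$. For a fresh cell, Proposition 3.6 applies to $v$ and $v^\Lambda$ with $r=\ell^2$. For any fixed $C_1$ it gives

$$|v-v^\Lambda|\le Ce^{2C_1\ell-c\ell^2}\le\delta/2\quad\text{on }Q_{C_1\ell}(z^\Lambda).\tag{4.1}$$

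By Lemma 4.1(iii), if a fresh cell flips, then $v$ has a droplet within distance $C\ell$ of $z^\Lambda$.

*Step 2 (Tracing back).* Let $z=(t,x)$ be non-calm for $v$. Follow a chain from $z$ to a seed, in a cell $\Lambda$ say. Call $z$ *transient* if $t<t^\Lambda+\ell$. In that case $z$ is within distance $C\ell$ of this seed. We claim that if $z$ is not transient, then some fresh flipping cell $\Lambda'$ satisfies

$$|x-x^{\Lambda'}|\le c_+(t-t^{\Lambda'})+C\ell^3.\tag{4.2}$$

Suppose first that $\Lambda$ is fresh. The chain has a point with time in $[t^\Lambda+\ell,t^\Lambda+\ell+S]$, and this point lies within $C\ell$ of $z^\Lambda$. By (4.1), $v^\Lambda$ has $\mathsf d^->\delta/2$ there. So $\Lambda$ flips by Lemma 4.1(iii), and we take $\Lambda'=\Lambda$.

If $\Lambda$ is not fresh, we restart from a non-calm point $z'\in Q^-_{3\ell^2}(z^\Lambda)$. This point is earlier than all seeds of $\Lambda$, so its chain ends in another cell. The seeds of $\Lambda$ lie in the core, so $z'$ is at distance at least $\ell^2$ from all other cells. Hence $z'$ is not transient. Time decreases along this procedure, so no cell is used twice and there are at most $\ell$ restarts. Each restart adds a displacement $O(\ell^2)$. This proves (4.2).

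Starting the argument at $z'$ also shows that (4.2) holds for $z=z^\Lambda$ whenever $\Lambda$ contains a seed and is not fresh.

*Step 3 (Conclusion).* Let $\mathcal K_t^\pm$ be the union of the discs $B(y,c_\pm(t-s)\pm\eta)$, where $(s,y)=o_\Lambda/T$ runs over the fresh flipping cells. Discs of negative radius are empty. By the last observation of Step 2, inside $B(0,W)$,

$$\mathcal K_t^-\subset\mathcal K_t(\Pi_\varepsilon)\subset\mathcal K_t^+.$$

Also $|\mathcal K_t^+\setminus\mathcal K_t^-|\le C_W\eta\,n_\varepsilon$, with $C_W$ independent of $\eta$.

If $x\in\mathcal K_t^-$, then $Q_R^-(Tt,Tx)$ consists of droplets, by Step 1 and (G). If $x\notin\mathcal K_t^+$ and $(Tt,Tx)$ is not within $C\ell$ of a seed, then $Q_R^-(Tt,Tx)$ is calm, by Step 2. The points $x$ excluded because of a nearby seed cover an area $O(\ell^3/T^2)=o(1)$.

We apply Proposition 3.5(iii) in the two cases, use $|v|\le C_0$ elsewhere, and integrate in $x$. This bounds the integral in the statement by $C_W\eta(1+n_\varepsilon)+o(1)(1+n_\varepsilon)$, uniformly in $t\le W$. Neither $T$ nor $\Pi_\varepsilon$ depends on $\eta$, so the claim follows by letting $\eta\to0$. ∎

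*Proof of Theorem 3.1.* The first assertion is Proposition 4.2. The Gaussian variable $\langle\sqrt\varepsilon Z(Tt,T\cdot),\varphi\rangle$ has variance $O(\varepsilon T^{-2})$. The map $\Pi\mapsto\langle\mathbf 1_{\mathcal K_t(\Pi)},\varphi\rangle$ is continuous for the vague topology. The second assertion therefore follows from Proposition 4.3 and the convergence of $\Pi_\varepsilon$. ∎

## 5 Pathwise estimates

This section is deterministic. We prove each statement for $g$-solutions and then transfer it by Lemma 2.2. We take $\delta$ so small that $f'\le-\mu<0$ on $(-\infty,3\delta]\cup[b-3\delta,\infty)$.

### 5.1 Barriers

We treat two cases in parallel. In case $(-)$ we assume $I(g)\le\Gamma'$, and in case $(+)$ we assume $I(g)\le2\Gamma$.

**Lemma 5.1.** *If $\delta$ is small enough, then in each case there is a function $w$, depending on $g$, with*

$$\|w\|_{\mathcal C^{1/2}(\mathbb R^3)}+\int_{\mathbb R}\|w(t)\|_{L^\infty}^2\,dt\le C\tag{5.1}$$

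*uniformly in $g$, and with the following property. In case $(-)$, $2\delta+w$ is a supersolution for $A[g]$. In case $(+)$, $b-2\delta+w$ is a subsolution for $A[g]$.*

*Proof.* In case $(-)$ put $e=2\delta$ and fix $\Gamma''\in(\Gamma',\Gamma)$. In case $(+)$ put $e=b-2\delta$ and $\Gamma''=3\Gamma$. Let $\tilde f(s)=f(e+s)-f(e)$ and $\tilde F(s)=-\int_0^s\tilde f$. Let $\tilde E$ be the corresponding energy, and write $\mathcal R(u)=\Delta u+\tilde f(u)$.

*Step 1 (Coercivity).* We claim that

$$\int\tilde F(u)\ge c\|u\|_{L^2}^2\quad\text{whenever }u\in H^1\text{ and }\tfrac12\|\nabla u\|_{L^2}^2\le\Gamma''.\tag{5.2}$$

In case $(+)$ this holds pointwise for small $\delta$, because $F(b+s)-F(b)\ge c(s^2+s^4)$.

In case $(-)$ we have $|\tilde F(s)-F(s)|\le C\delta(s^2+|s|^3)$ and $\|u\|_{L^3}^3\le C\|u\|_{L^2}^2$. So it suffices to prove (5.2) for $F$. If it fails, then after a dilation there are $u_n$ with $\|u_n\|_{L^2}=1$, $\frac12\|\nabla u_n\|_{L^2}^2\le\Gamma''$ and $\limsup\int F(u_n)\le0$. We may replace $u_n$ by the symmetric decreasing rearrangement of $|u_n|$. A subsequence then converges weakly in $H^1$, and strongly in $L^3$ and $L^4$, to some $u$ with

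$$\tfrac{ab}2-\tfrac{a+b}3\int u^3+\tfrac14\int u^4\le0.$$

Thus $u\ne0$, and $\int F(u)\le0$ since $\|u\|_{L^2}\le1$. This contradicts $\Gamma''<\Gamma$.

*Step 2 (No other critical points).* By (5.2), the set $\mathcal W=\{u:\frac12\|\nabla u\|_{L^2}^2\le\Gamma'',\ \tilde E(u)\le\Gamma''\}$ is bounded in $H^1$. We claim that

$$\|u\|_{H^2}\le C\|\mathcal R(u)\|_{L^2}\quad\text{for }u\in\mathcal W\cap H^2.\tag{5.3}$$

Otherwise take $u_n$ with $\|u_n\|_{H^2}>n\|\mathcal R(u_n)\|_{L^2}$. Since $\tilde f(u_n)$ is bounded in $L^2$, the sequence $u_n$ is bounded in $H^2$ and $\mathcal R(u_n)\to0$. Since $\tilde f'(0)<0$, (5.3) holds whenever $\|u\|_{L^\infty}$ is small. So after a translation $|u_n(0)|\ge c$. A weak limit $\phi\in H^2$ is then non-zero, with $\mathcal R(\phi)=0$ and $\frac12\|\nabla\phi\|_{L^2}^2\le\Gamma''$. In two dimensions Pohozaev's identity [BL83] reads $\int\tilde F(\phi)=0$. This contradicts (5.2).

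*Step 3 (Energy estimate).* Suppose first that $g$ vanishes before some time. Let $u\in C_tH^1$ solve $\partial_tu=\mathcal R(u)+g$ and vanish before that time. For $\vartheta\in(0,1)$,

$$\frac d{dt}\tilde E(u)=-\|\mathcal R(u)\|_{L^2}^2-\langle\mathcal R(u),g\rangle\le-\vartheta\|\mathcal R(u)\|_{L^2}^2+\frac{\|g(t)\|_{L^2}^2}{4(1-\vartheta)}.$$

For small $\vartheta$ this gives $\tilde E(u(t))<\Gamma''$. By (5.2) and continuity, $\frac12\|\nabla u\|_{L^2}^2$ never reaches $\Gamma''$. So $u$ stays in $\mathcal W$, and by (5.3) it is bounded in $L^2_tH^2$.

Put $w=u-\zeta_g$. It is bounded in $L_t^2H^2\subset L^2_tL^\infty$. Both $w$ and $(\partial_t-\Delta)w=\tilde f(u)-K'*g$ are bounded in $L_t^\infty L^2$, which gives the Hölder bound. Finally,

$$(\partial_t-\Delta)(e+u)=f(e+u)+g-f(e),$$

and $f(2\delta)<0<f(b-2\delta)$. For general $g$, apply this to $g\mathbf 1_{t>-n}$ and take a locally uniform limit along a subsequence. ∎

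This fixes $\delta$.

### 5.2 Good and bad times

Let $\tau\ge2$ and $\rho_0$ be as in Lemma B.1, and put $\hat c_\pm=c_*\pm\eta/2$. By Lemmas B.1 and 2.2 there is $\kappa>0$ with the following property. If $I(g)\le2\Gamma$ and

$$\|g\|_{L^2([t-1/\kappa,\,t+1/\kappa]\times\mathbb R^2)}\le\kappa,\tag{5.4}$$

then every $g$-solution satisfies, for all $x$ and all $r\ge\rho_0$,

$$\begin{aligned}v(t-\tau)\le3\delta\text{ on }B(x,\hat c_+\tau)&\ \Longrightarrow\ v(t,x)\le\delta/3,\\ v(t-\tau)\ge b-3\delta\text{ on }B(x,r)&\ \Longrightarrow\ v(t)\ge b-\delta/3\text{ on }B(x,r+\hat c_-\tau).\end{aligned}\tag{5.5}$$

The case $r>\rho_0$ follows from $r=\rho_0$ by moving the centre.

Call a time $t$ *good* if (5.4) holds and $|w|\le\delta/2$ on $[t-\tau,t]\times\mathbb R^2$, where $w$ is the barrier of the case under consideration. Otherwise call it *bad*. By (5.1) and the bound on $I(g)$, the bad times are covered by $N$ unit intervals, with $N$ independent of $g$. This fixes $N$. Every progression of step $\tau$ contains at most $N$ bad times.

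**Lemma 5.2.** *There is $r_*$ such that the following holds for all $g$-solutions and all good times $s,t$ with $t\ge s+\tau$.*

$(-)$ *If $v(s)\le\delta$ on $B(x,\hat c_+(t-s)+r_*)$, then $v(t,x)\le\delta/3$.*

$(+)$ *If $v(s)\ge b-\delta$ on $B(x,\rho_0+r_*)$, then $v(t)\ge b-\delta/3$ on $B(x,\hat c_-(t-s))$.*

*Proof.* Let $t_0=s$, and let $t_1<\dots<t_n=t$ be the good times in $(t-\tau\mathbb N_0)\cap[s+\tau,t]$. The gaps $[t_{i-1},t_i-\tau]$ have length at most $(N+1)\tau$, and at most $N+1$ of them have positive length.

Suppose that $v(t_{i-1})\le\delta$ on a disc. Then $v\le2\delta+w$ on that disc at time $t_{i-1}$. By (2.7), $v(t_i-\tau)\le3\delta$ on the concentric disc whose radius is smaller by a constant $r_0$. Nothing is lost if the gap has length zero. Now (5.5) gives $v(t_i)\le\delta/3$, after a further loss of $\hat c_+\tau$ in the radius. Induction proves $(-)$ with $r_*=(N+1)r_0$.

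For $(+)$ we use the subsolution $b-2\delta+w$ across the gaps, and the second line of (5.5). The radius never falls below $\rho_0$. We enlarge $r_*$ by $c_*(N+1)^2\tau$ to make up for the absence of growth during the gaps. ∎

Set $\rho=\rho_0+r_*+c_+(3N+1)\tau$. If $(t,x)$ is calm, then $v\le\delta$ on $B(x,\rho)$ at $N+1$ of the times $t-j\tau$, $0\le j\le 2N$, and one of these times is good. So in case $(-)$,

$$(t,x)\text{ calm},\ \ 1\le k\le N+1,\ \ t+k\tau\text{ good}\quad\Longrightarrow\quad v(t+k\tau,x)\le\delta.\tag{5.6}$$

In case $(+)$ the same holds for droplets, with the conclusion $v(t+k\tau,x)\ge b-\delta$.

**Lemma 5.3.** *In case $(-)$, let $v$ be a $g$-solution that is calm on $(-\infty,0]\times\mathbb R^2$. Then $v+\zeta_g\le3\delta$ on $\mathbb R^2$ at all times outside a set of measure at most $C$, and $\|v(0)\|_{L^2}\le C$.*

*In case $(+)$, if all points of this half-space are droplets, then $\|v(0)-b\|_{L^2}\le C$.*

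*Proof.* By (5.6), $v\le\delta\le2\delta+w$ at every good negative time. By comparison, $v\le2\delta+w$ everywhere. The first claim follows because $w$ and $\zeta_g$ are bounded in $L^2_tL^\infty$.

The function $u=v+\zeta_g$ solves $(\partial_t-\Delta)u=qu+g$ with $q=f(u)/u$. We always have $q\le1$, and $q\le-\mu$ outside the exceptional times. Kato's inequality, with the initial time sent to $-\infty$, gives

$$|u(0)|\le C\int_0^\infty e^{-\mu s}e^{s\Delta}|g(-s)|\,ds.$$

Hence $u(0)$, and so $v(0)$, is bounded in $L^2$. Case $(+)$ is the same with $u-b$ in place of $u$. ∎

### 5.3 Proof of Proposition 3.5

We first consider $g$-solutions.

*Part (i), in case $(+)$.* At some good time in $[t-2N\tau,t]$ we have $v\ge b-\delta$ on $B(x,\rho)$. At least $N+1$ of the times $t+s-j\tau$, $0\le j\le2N$, are good. At each of them, Lemma 5.2 gives $v\ge b-\delta/3$ on $B(x,\hat c_-(s-2N\tau))$. If $S$ is large, this disc contains $B(x,c_-s+\rho)$. Hence $\mathsf d^+(t+s,y)\le\delta/3$.

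*Part (ii), in case $(-)$.* Suppose that $(t-S,y)$ is calm for all $y\in B(x,c_+S)$. One of the times $t-S+k\tau$, $1\le k\le N+1$, is good. By (5.6), $v\le\delta$ on $B(x,c_+S)$ at that time. By Lemma 5.2, $v\le\delta/3$ on $B(x,\eta S/2-r_*)$ at every good time $t-j\tau$, $0\le j\le2N$. If $S$ is large, this gives $\mathsf d^-(t,x)\le\delta/3$.

*Part (iii).* In the situation of Lemma 5.3, the two means are at most $C/\rho_1$. We choose $\rho_1$ so that this is at most $\eta/2$.

Now suppose that one of (i)–(iii) fails along a sequence $R_n\to\infty$. Translate $z$ to the origin and apply Lemma 2.2. The limit is a $g$-solution with $I(g)\le2\Gamma$, and with $I(g)\le\Gamma'$ if $z$ is not a seed. Being calm and being a droplet are preserved under locally uniform limits. So the limit violates one of the bounds just proved, since $\delta/3<\delta/2$ and $\eta/2<\eta$. ∎

### 5.4 Proof of Proposition 3.6

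Write $Y=v-v'$. We first show that, for large $R$, two implications hold at every point $z=(t,x)$ such that the two fields agree on $Q_{R+1}(z)$:

$$z\text{ regular}\quad\Longrightarrow\quad\max_{(s,y)\in Q_R^-(z)}e^{2(t-s)}|Y(s,y)|\ge2|Y(z)|,\tag{5.7}$$

$$z\text{ not a seed},\ Q_R^-(z)\text{ calm for }v\text{ and }v'\quad\Longrightarrow\quad\max_{Q_R^-(z)}|Y|\ge2|Y(z)|.\tag{5.8}$$

The difference solves the linear equation

$$(\partial_t-\Delta)Y=\Big(\int_0^1f'(v'+\lambda Y)\,d\lambda+A_1+A_2(v+v')\Big)Y.$$

Suppose that (5.8) fails at $z=0$ along $R_n\to\infty$. By Lemma 2.2 we may assume that $v_n$ and $v_n'$ converge to $g$-solutions $v$ and $v'$ with $I(g)\le\Gamma'$. Both limits are calm at all times $t\le0$. The functions $Y_n/Y_n(0)$ are bounded by $2$ on $Q^-_{R_n}$. By Lemma 2.1(i), a subsequence converges locally in $\mathcal C^{1/2}$ on $\{t\le0\}$ to a bounded function $y$ with $y(0)=1$ and

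$$(\partial_t-\Delta)y=qy,\qquad q=\int_0^1f'\big(\zeta_g+v'+\lambda(v-v')\big)\,d\lambda .$$

We always have $q\le1$. By Lemma 5.3, $q\le-\mu$ outside a set of times of finite measure. So (2.6), applied to $\pm y$ with $s\to-\infty$, gives $y=0$. This is a contradiction.

For (5.7) we apply the same argument to $e^{-2s}Y_n(s,\cdot)$. The limiting potential is $q-2\le-1$, so calmness is not needed.

Now let $z=(t,x)\in Q_r(z_0)$. Starting from $z$, move $n=\lfloor r/R\rfloor$ times to a maximising point. Use (5.7) while the current time exceeds $t_0$, and (5.8) afterwards. All points visited lie in $Q_{2r}(z_0)$, where $|Y|\le2C_0$. The steps of the first kind cover a total time of at most $(t-t_0)_++R$. Hence

$$2^n|Y(z)|\le2C_0\,e^{2(t-t_0)_++2R}.\qquad∎$$

## 6 Estimates on nucleation

### 6.1 Proof of Proposition 3.8

The spatial mean of $\sqrt\varepsilon Z^\Lambda$ is Gaussian with variance $O(\varepsilon\ell^{-6})$. So by (3.1), condition (a) fails with probability $O(\ell^{-189})$.

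There are $O(\ell^9)$ lattice points in $\Lambda$ outside the core, so a seed lies there with probability $O(\ell^{-90.5})$. In the core, $A$ and $A^\Lambda$ have the same seeds, and two points at distance more than $3R$ are seeds independently. Such a pair therefore exists with probability $O(\ell^{20-199})$. This settles (b).

It remains to treat (c). We take $o_\Lambda=0$ and write $A,v$ for $A^\Lambda,v^\Lambda$. Fix a smooth $g_0\ge0$ with compact support in $(0,1)\times\mathbb R^2$ and $I(g_0)=\Gamma/1000$.

*Step 1 (A small push creates a droplet).* Call $z=(k,x)\in\mathbb Z^3$ *critical* if

$$\sup_{B(x,1)}v(k,\cdot)\ge a/2\quad\text{and}\quad|v(s,y)-v(k,y)|\le1/R_1\ \text{ for }(s,y)\in Q_{R_1}^-(z).$$

This event is $\mathcal F_k$-measurable, and it forces $k>0$. Let

$$U_z=\big\{\|A-A[g_0(\cdot-z)]\|_{Q_{R_1}(z)}\le1/R_1\big\}.$$

We claim that, for $R_1$ large, if $z$ is critical and $U_z$ occurs, then $Q_{R_1}(z)$ contains a droplet. Otherwise Lemma 2.2 yields a $g_0$-solution which is non-zero and stationary for $t\le0$, and has $\mathsf d^+\ge\delta$ everywhere. This contradicts Lemma B.3. We fix such an $R_1$.

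*Step 2 (The push is likely enough).* Shifting $\xi$ by $g/\sqrt{2\varepsilon}$, with $g$ smooth, replaces $A(v)$ by $A(v+\zeta_g)+A[g](v)$. So there is $\kappa_1>0$ such that the shift by $g_0(\cdot-z)/\sqrt{2\varepsilon}$ maps the event $V_z=\{\|A\|_{Q_{R_1}(z)}\le\kappa_1\}$ into $U_z$.

Call $z$ *ready* if $\mathbb P(V_z\mid\mathcal F_k)\ge1/2$. The shift only affects the noise after time $k$. By the Cameron–Martin theorem and the Cauchy–Schwarz inequality, at a ready point with $k\ge0$,

$$\mathbb P(U_z\mid\mathcal F_k)\ge\tfrac14e^{-2I(g_0)/\varepsilon}\ge\ell^{-1/4}.$$

Let $k_1$ be the first integer time at which some lattice point is critical and ready, and let $k_{i+1}$ be the first such time after $k_i+R_1$. At time $k_i$ select such a point $z_i$ by a fixed rule. Call the $i$-th trial successful if $U_{z_i}$ occurs; this is decided by time $k_i+R_1$. The probability that $\lceil\ell^{1/2}\rceil$ trials take place and all fail is at most $\exp(-\ell^{1/4})$.

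*Step 3 (A long chain produces many trials).* Call a lattice point $z$ *quiet* if $\|A\|_{Q_{R_2}(z)}\le1/R_2$. We claim that, for $R_2$ large, if $z$ is not calm and $\lfloor z\rfloor$ is quiet, then $Q_{R_2}(z)$ contains a critical point.

Otherwise take counterexamples $v_n$ with $R_2\to\infty$, translated by $\lfloor z\rfloor$. By Lemma 2.2 they converge to a solution of (2.1) with $\mathsf d^-\ge\delta$ somewhere, so the limit is non-zero. By Lemma B.2, it satisfies the two inequalities defining criticality strictly at some lattice point. That point is then critical for $v_n$ when $n$ is large, a contradiction.

By (2.4) and Markov's inequality, a lattice point fails to be both quiet and ready with probability at most $e^{-c/\varepsilon}$. These events have a finite range of dependence on the torus. So a given box of side $\varepsilon^{-2}$ contains more than $N_1$ such points with probability at most $(C\varepsilon^{-6}e^{-c/\varepsilon})^{N_1/C}$. We fix $N_1$ so large that, with probability at least $1-\ell^{-100}$, this happens for no lattice box of that size meeting $\Lambda$.

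On this event, consider $\lceil1/\varepsilon\rceil$ consecutive points of a chain. Together with their $R_2$-neighbourhoods they lie in one such box. So for one of them, all lattice points within distance $R_2$ are quiet and ready. One of these lattice points is critical.

A chain of $\ell/(2S)$ points starting at time $t$ therefore produces at least $c\varepsilon\ell>\lceil\ell^{1/2}\rceil$ trials by time $t+R_2$. Outside the exceptional event of Step 2, one of them succeeds, and Step 1 gives a droplet by time $t+R_1+R_2$. Thus (c) fails with probability $O(\ell^{-100})$. ∎

### 6.2 Proof of Proposition 3.9

As is usual in Freidlin–Wentzell theory, the control follows a time-reversed trajectory of the gradient flow. We construct $g_*$ with $I(g_*)\le\Gamma+3\theta$, which suffices.

*Step 1 (A path of low energy).* Take a competitor $u$ in (2.2) with $\frac12\|\nabla u\|_{L^2}^2<\Gamma+\theta$. A non-zero function in $H^1$ cannot take only finitely many values, so $f(u)\not\equiv0$. A small perturbation therefore gives $\psi\in C_c^\infty$ with $\int F(\psi)<0$ and $\frac12\|\nabla\psi\|_{L^2}^2<\Gamma+\theta$. We have

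$$E\big(\sigma\psi(\cdot/\lambda)\big)=\tfrac{\sigma^2}2\|\nabla\psi\|_{L^2}^2+\lambda^2\int F(\sigma\psi).$$

First raise $\sigma$ from $0$ to $1$ at a small value of $\lambda$, and then increase $\lambda$. This gives a path $(\gamma_r)_{r\in[0,1]}$ in $C_c^\infty$, continuous in $L^\infty$, with $\gamma_0=0$, $E(\gamma_r)\le\Gamma+\theta$ and $E(\gamma_1)<0$.

Let $u_r$ solve (2.1) with initial value $\gamma_r$. Let $\mathcal O$ be the set of $r$ such that $\|u_r(t)\|_{L^\infty}<a/2$ for some $t$. It is relatively open and contains $0$. For $r\in\mathcal O$, the solution $u_r$ decays exponentially in $H^1\cap L^\infty$, so

$$E(\gamma_r)=\int_0^\infty\|\partial_tu_r\|_{L^2}^2\,dt\ge0.\tag{6.1}$$

Hence $1\notin\mathcal O$. Let $\bar r$ be the smallest parameter outside $\mathcal O$.

*Step 2 (Crossing the barrier).* The solution $u_{\bar r}$ is bounded, and $\|u_{\bar r}(t)\|_{L^\infty}\ge a/2$ for all $t$. So suitable translates of it, by times tending to infinity, converge to a non-zero solution of (2.1) on $\mathbb R^3$. By Lemma B.2 and a diagonal argument, there are points $z_n$, with times tending to infinity, such that $u_{\bar r}(z_n+\cdot)$ converges locally uniformly to a non-zero stationary solution.

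Take $g_0$ as in Lemma B.3 with $I(g_0)\le\theta$. By that lemma and (2.6), for some large $n$ the solution started from $\gamma_{\bar r}$ with forcing $g_0(\cdot-z_n)$ has $\mathsf d^+<\delta$ at a point $\hat z$. We may take $\hat z$ more than $2N\tau+1$ after the end of the forcing. By (2.6) again, the same holds with $\gamma_r$ in place of $\gamma_{\bar r}$, for some $r<\bar r$.

*Step 3 (Climbing to $\gamma_r$).* Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $t\le0$ put

$$\tilde u(t)=\chi(t+k)\,u_r(-t),\qquad g_1=(\partial_t-\Delta)\tilde u-f(\tilde u),$$

and put $g_1=0$ for $t>0$. On $[1-k,0]$ we have $g_1(t)=-2(\partial_tu_r)(-t)$. The contribution of $[-k,1-k]$ to $I(g_1)$ tends to $0$ as $k\to\infty$. By (6.1), $I(g_1)\le\Gamma+2\theta$ for large $k$.

Let $g_*=g_1+g_0(\cdot-z_n)$. Every $g_*$-solution solves (2.1) before time $-k$, so it is non-negative there. By comparison with the trajectory just constructed, it has $\mathsf d^+(\hat z)<\delta$. The existence of $R_*$ now follows from Lemma 2.2. ∎

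## 7 Application to Avrami's law

The law of $X$ is invariant under spatial translations. So the mean magnetisation

$$M_\varepsilon(t)=\mathbb E\langle X(t),\varphi\rangle=m_-+\mathbb Ev(t,0),\qquad\varphi\in C_c^\infty(\mathbb R^2),\ \int\varphi=1,$$

does not depend on $\varphi$.

**Theorem 7.1.** *As $\varepsilon\to0$,*

$$\sup_{t\ge0}\ \Big|\frac{M_\varepsilon(T_\varepsilon t)-m_-}{m_+-m_-}-\Big(1-e^{-\pi c_*^2t^3/3}\Big)\Big|\longrightarrow0 .$$

*In particular, $M_\varepsilon(e^{\beta/\varepsilon})$ tends to $m_-$ if $\beta<\Gamma/3$, and to $m_+$ if $\beta>\Gamma/3$.*

*Proof.* By Lemma 2.1(ii), $\mathbb E|v(z)|^2$ is bounded uniformly in $z$ and $\varepsilon$. So all spatial averages of $v$ are uniformly integrable. It suffices to consider times $s_\varepsilon$ with $s_\varepsilon/T_\varepsilon\to t\in[0,\infty]$.

If $t<\infty$, Proposition 4.3 and the convergence of $\Pi_\varepsilon$ give

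$$M_\varepsilon(s_\varepsilon)-m_-\longrightarrow b\,\mathbb P\big(0\in\mathcal K_t(\Pi)\big)=b\big(1-e^{-\pi c_*^2t^3/3}\big).$$

Here $\pi c_*^2t^3/3$ is the volume of the backward cone of $(t,0)$.

Now let $t=\infty$. By (3.1), with probability tending to $1$ all points within distance $e^{\Gamma/(2\varepsilon)}$ of $(s_\varepsilon,0)$ are regular. Passing to a subsequence, we distinguish two cases.

Suppose that $s_\varepsilon\le e^{0.45\,\Gamma/\varepsilon}$. For large $W$, the set $\mathcal K_W(\Pi_\varepsilon)$ contains the origin with probability close to $1$. On that event, the proof of Proposition 4.3 gives a fresh flipping cell, and hence a droplet of $v$, within distance $O(T_\varepsilon)$ of the space-time origin.

Suppose that $s_\varepsilon>e^{0.45\,\Gamma/\varepsilon}$, and put $r=e^{0.4\,\Gamma/\varepsilon}$. The region $[s_\varepsilon-2r,s_\varepsilon-r]\times B(0,c_*r/4)$ contains $cr^3$ lattice points that are triggers independently. For small $\theta$, each is a trigger with probability at least $e^{-1.1\,\Gamma/\varepsilon}$. So with probability tending to $1$ there is a droplet within distance $R_*$ of this region.

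In both cases (G) shows that $Q_R^-(s_\varepsilon,0)$ consists of droplets. By Proposition 3.5(iii), the mean of $|v(s_\varepsilon,\cdot)-b|$ over $B(0,\rho_1)$ is then at most $\eta$. Since $W$ and $\eta$ are arbitrary, $M_\varepsilon(s_\varepsilon)\to m_+$. ∎

## Appendix A

Local bounds that do not depend on boundary data are known for much more singular equations [MW20]. We give a short proof of the version we need, by the blow-up method of [PQS07].

*Proof of Lemma 2.1.* (i) Let $1\le r<r'<2$. The interior Schauder estimate, the product estimate and interpolation give, for some $p>0$,

$$\|w\|_{\mathcal C^{3/4}(Q_r^-)}\le\frac{C(M)}{(r'-r)^p}\big(1+\|w\|_{\mathcal C^{1/2}(Q_{r'}^-)}\big)\le\frac{C(M)}{(r'-r)^p}\big(1+\|w\|_{\mathcal C^{3/4}(Q_{r'}^-)}^{2/3}\big).$$

The first inequality shows that these norms are finite. By Young's inequality, the right hand side is at most $\frac12\|w\|_{\mathcal C^{3/4}(Q_{r'}^-)}+C(M)(r'-r)^{-3p}$. The standard iteration over radii in $[1,3/2]$ absorbs the first term.

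(ii) Suppose that $\sup_{Q_1^-}|v_n|\ge n(1+\|A^n\|_{Q_2^-})^2$. Let $d$ be the parabolic distance to the bottom and sides of $Q_2^-$. Let $z_n$ maximise $d\,|v_n|$ on $Q_2^-$, and put $\lambda_n=|v_n(z_n)|$. Then $\lambda_nd(z_n)\to\infty$ and $\lambda_n\ge cn(1+\|A^n\|_{Q_2^-})^2$. Set

$$\tilde v_n(t,x)=\lambda_n^{-1}v_n\big(z_n+(\lambda_n^{-2}t,\lambda_n^{-1}x)\big).$$

We have $|\tilde v_n(0)|=1$, and $|\tilde v_n|\le2$ on boxes that exhaust $\{t\le0\}$. Moreover $(\partial_t-\Delta)\tilde v_n+\tilde v_n^3$ is a quadratic polynomial in $\tilde v_n$. On each fixed box its coefficients have norm at most $C\lambda_n^{-7/8}(1+\|A^n\|_{Q_2^-})$, which tends to $0$.

By (i), a subsequence converges to a bounded solution of $(\partial_t-\Delta)\tilde v=-\tilde v^3$ on $\{t\le0\}$ with $|\tilde v(0)|=1$. Comparison with the ODE $\dot y=-y^3$ shows that such a solution vanishes. This is a contradiction. ∎

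## Appendix B

The first lemma is a form of the classical spreading results of [FM77, AW78].

**Lemma B.1.** *There are $\rho_0$ and $\tau\ge2$ such that every solution $u:[0,\infty)\times\mathbb R^2\to[0,b]$ of (2.1) satisfies*

$$\begin{aligned}u(0)\le3\delta\text{ on }B(0,\hat c_+\tau)&\ \Longrightarrow\ u(\tau,0)\le\delta/4,\\ u(0)\ge b-3\delta\text{ on }B(0,\rho_0)&\ \Longrightarrow\ u(\tau)\ge b-\delta/4\text{ on }B(0,\rho_0+\hat c_-\tau).\end{aligned}$$

*Proof.* For small $\theta\ne0$, the cubic $f+\theta$ has zeros $e_\theta<a_\theta<b_\theta$ close to $0,a,b$. Both $e_\theta$ and $b_\theta-b$ have the sign of $\theta$. An increasing solution of $\Phi'=(\Phi-e_\theta)(b_\theta-\Phi)/\sqrt2$ satisfies

$$c_\theta\Phi'=\Phi''+f(\Phi)+\theta,\qquad c_\theta=(e_\theta+b_\theta-2a_\theta)/\sqrt2.$$

Take $|\theta|$ so small that $\hat c_-<c_\theta<\hat c_+$, $|e_\theta|<\delta/4$ and $|b_\theta-b|<\delta/4$.

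Let $n(x)=\sqrt{1+|x|^2}$ and $U_\pm=\Phi\big(\pm(n(x)-\varrho(t))\big)$, where $\dot\varrho=\mp c_\theta$. Then

$$\big|(\partial_t-\Delta)U_\pm-f(U_\pm)-\theta\big|\le Cn^{-1}e^{-c|n-\varrho|}.$$

This is less than $|\theta|$ as long as $\varrho$ exceeds a constant $\varrho_0$. So $U_+$ is a supersolution if $\theta>0$, and $U_-$ is a subsolution if $\theta<0$.

For the first claim take $\theta>0$. Compare $u$ with the solution of the ODE started at $3\delta$, using (2.7). This gives $t_1,r_1$, independent of $\tau$, such that $u(t_1)\le e_\theta$ on $B(0,\hat c_+\tau-r_1)$. Since $b_\theta>b$, we have $u(t_1)\le U_+(t_1)$ for $\varrho(t_1)=\hat c_+\tau-r_2$, with a suitable constant $r_2$. As $\tau\to\infty$ we have $\varrho(\tau)\to\infty$, and so $u(\tau,0)\le U_+(\tau,0)\to e_\theta$.

For the second claim take $\theta<0$. In the same way, $u(t_1)\ge b_\theta$ on $B(0,\rho_0-r_1)$. Put $\varrho(t_1)=\varrho_0+1$. Since $e_\theta<0$, the function $U_-(t_1)$ is negative outside a fixed disc. So $u(t_1)\ge U_-(t_1)$ if $\rho_0$ is large. As $\tau\to\infty$, $U_-(\tau)\to b_\theta$ uniformly on $B(0,\rho_0+\hat c_-\tau)$. ∎

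The next proof uses a localised energy balance, in the spirit of [GS01].

**Lemma B.2.** *Let $u:\mathbb R^3\to[0,b]$ be a non-zero solution of (2.1). Then some sequence of space-time translates of $u$ converges locally uniformly to a stationary solution $\phi$ with $\sup\phi\ge a$.*

*Proof.* By comparison with the ODE, every non-zero stationary solution with values in $[0,b]$ has supremum at least $a$. Suppose that no such solution is a limit of translates. All derivatives of $u$ are bounded, so by compactness there is $r$ such that

$$u(z)\ge a/2\quad\Longrightarrow\quad\int_{Q_r(z)}|\partial_tu|^2\ge1/r.$$

Let $\omega=e^{-\sigma(|t|+|x|)}$ with $\sigma\in(0,1]$. All integrals below are over $\mathbb R^3$, and all constants are independent of $\sigma$. Integrating the last implication against $\omega$ gives

$$\int\omega\,\mathbf 1_{\{u\ge a/2\}}\le C\int\omega|\partial_tu|^2.$$

Test (2.1) with $\omega u$ and use $uf(u)\le-cu^2+C\mathbf 1_{\{u\ge a/2\}}$. For small $\sigma$ this gives

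$$\int\omega\,(u^2+|\nabla u|^2)\le C\int\omega\,\mathbf 1_{\{u\ge a/2\}}.$$

Test (2.1) with $\omega\,\partial_tu$ and use $|F(u)|\le Cu^2$. This gives

$$\int\omega|\partial_tu|^2\le C\sigma\int\omega\,(u^2+|\nabla u|^2).$$

For small $\sigma$, the three inequalities force $u=0$, a contradiction. ∎

A bounded stationary solution $\phi$ is *stable* if $\int|\nabla\psi|^2-f'(\phi)\psi^2\ge0$ for all $\psi\in C_c^\infty(\mathbb R^2)$. We use the following known fact: a bounded stable solution in $\mathbb R^2$ is either constant or a strictly monotone function of one linear coordinate. This follows from the Liouville theorem of [BCN97]; see [Da05].

The two limits of a strictly monotone profile would be distinct zeros of $f$ with the same value of $F$. There is no such pair. Also $f'(a)>0$. Hence $0$ and $b$ are the only stable solutions.

**Lemma B.3.** *Let $\phi\ne0$ be a bounded stationary solution of (2.1). Let $g_0\ge0$ be smooth and non-zero, with compact support in $(0,1)\times\mathbb R^2$. Then the bounded solution of $(\partial_t-\Delta)u=f(u)+g_0$ with $u(0)=\phi$ converges to $b$ locally uniformly as $t\to\infty$.*

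*Proof.* Comparison with the ODE gives $\limsup_{t\to\infty}\sup_xu\le b$. So we may assume that $\phi\ne b$. Then $\phi$ is not stable, and $-\Delta-f'(\phi)$ has a negative principal Dirichlet eigenvalue on some disc. Let $\psi\ge0$ be the eigenfunction, extended by zero.

For small $\sigma>0$, the function $\phi+\sigma\psi$ is a subsolution of (2.1) and is not stationary. By the strong maximum principle $u(1)>\phi$ everywhere, so $u(1)\ge\phi+\sigma\psi$ for small $\sigma$. The solution $\underline u$ of (2.1) started from $\phi+\sigma\psi$ increases locally uniformly to a stationary solution $\phi_1\ne0$, and $\underline u(1)<\phi_1$ everywhere.

If $\phi_1$ were not stable, the same construction would give a supersolution $\phi_1-\sigma_1\psi_1$ lying above $\underline u(1)$. This is incompatible with $\underline u\to\phi_1$. So $\phi_1$ is stable, and hence $\phi_1=b$. ∎
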